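\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calE}{{\mathcal{E}}}
\newcommand{\calK}{{\mathcal{K}}}
\newcommand{\calZ}{{\mathcal{Z}}}
\newcommand{\frg}{{\mathfrak{g}}}
\newcommand{\frh}{{\mathfrak{h}}}

\title{Universal dynamics for the $N$ body problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the plane $N$ body problem with fixed masses has universal dynamics:
every symplectic embedding of a ball of dimension $2N-4$ is approximated, with any number
of derivatives, by renormalized return maps on locally invariant submanifolds.
This holds for every $N\ge3$, on an open set of levels of energy and angular momentum,
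when one body is much heavier than the others. For $N=3$ we assume that the two small masses
are different. The proof combines the shadowing of collision chains with a finite criterion
for universality which requires no perturbation of the system.
\end{abstract}

\section{Introduction}

The question of how complicated the motion of gravitating bodies can be goes back to Poincar\'e \cite{Poi}.
Symbolic dynamics in the three body problem was found by Sitnikov, Alexeyev and Moser
(see \cite{Moser}, and \cite{GMPS} for general masses).
Recently Guardia and Paradela \cite{GP} constructed symplectic blenders in the three body problem,
and Gorodetski and Kaloshin \cite{GK} constructed Newhouse domains for the Sitnikov problem
and for the restricted circular problem. Each of these results exhibits one particular phenomenon.

A much stronger property is universality, introduced by Turaev \cite{Tur1,Tur2}
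(see also Bonatti and D\'\i az \cite{BD}). A symplectic map is universal if its iterates,
written in suitable coordinates on small balls, approximate all symplectic maps of a ball.
Such a system contains every phenomenon which is robust for maps of that dimension.
Universal area preserving maps are generic in the Newhouse domain \cite{GTS} and near
elliptic points \cite{GT}. However, the proofs perturb the map in an infinite dimensional space,
while the $N$ body problem has only finitely many parameters.
Garrido and Mart\'\i n \cite{GM} recently obtained universal dynamics in a family of models
of celestial mechanics. We know of no such result for the unrestricted $N$ body problem,
in any dimension.

In this paper we prove that the plane $N$ body problem is universal in dimension $2N-4$
when one mass dominates. The masses, the energy and the angular momentum are fixed
\emph{before} the map to be approximated is chosen, and no genericity assumption is made.
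In particular, a single level of a single three body problem reproduces every
area preserving map of a disk with arbitrary accuracy.

We use the idea by which Bolotin \cite{Bol:sphere} proved chaotic behavior of the two body
problem on a sphere. A weak Newtonian singularity can turn the relative velocity by a prescribed angle.
Hence nondegenerate collision orbits can be joined in any order, and the resulting chains are shadowed,
as in the anti-integrable limit of Aubry \cite{Aubry}. This method is due to Bolotin and MacKay \cite{BM}.
It was extended to the second species solutions of the unrestricted problem in \cite{BN,Bol:bill},
where collision orbits define symplectic maps of the remaining variables.
We show that for nearly parabolic orbits these maps are explicit, and that their compositions
approximate any given finite set of affine maps and cubic Hamiltonian flows.

For fixed masses this gives only a finite accuracy. The second ingredient is a renormalization
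argument which shows that a certain finite accuracy improves itself indefinitely.
It adapts the commutator method of Solovay and Kitaev \cite{DN} from quantum computation.
As in \cite{BG}, inverse maps are not available. Commutators and rescaling were used
to produce flows in pseudogroups of holomorphic maps in \cite{LR}.

\section{Main result}

Let $N=n+1$ and let the masses be $1,\mu m_1,\dots,\mu m_n$. We call the small bodies planets.
In heliocentric coordinates $x_i\in\R^2$ with scaled momenta $y_i$, the Hamiltonian is
\begin{equation}
\label{eq:H}
H_\mu=\sum_{i=1}^n\Big(\frac{|y_i|^2}{2m_i}-\frac{m_i}{|x_i|}\Big)
+\frac\mu2\Big|\sum_{i=1}^ny_i\Big|^2-\mu\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}.
\end{equation}
We fix the angular momentum $G=\sum\det(x_i,y_i)$ and reduce the rotational symmetry.
A cross section of the reduced flow on an energy level $\{H_\mu=h\}$ is a symplectic manifold
of dimension $4n-4$.

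Let $\omega$ be the standard symplectic form on $\R^{2k}$ and $B$ the closed unit ball.
We call a Hamiltonian flow $\Phi^t$ on an energy level {\it universal in dimension $2k$}
if the following holds. For any smooth symplectic embedding $f$ of a neighborhood of $B$ into $\R^{2k}$,
any $r\ge1$ and any $\eps>0$, there exist:
\begin{itemize}
\item a $C^r$ embedding $\Psi$ of a ball $B'\supset B$ into a cross section, which pulls back the symplectic
form to a positive constant multiple of $\omega$;
\item a symplectic map $g:B\to B'$ with $\|g-f\|_{C^r(B)}<\eps$;
\item a $C^r$ function $T>0$ such that $\Phi^{T(z)}(\Psi(z))=\Psi(g(z))$ for $z\in B$.
\end{itemize}
Thus $g$ is a renormalized return map in the sense of \cite{Tur1}, taken on a locally invariant submanifold.

\begin{thm}
\label{thm:main}
Let $n\ge2$ and $m_1,\dots,m_n>0$. If $n=2$, suppose that $m_1\ne m_2$.
There is $\delta_0>0$ with the following property. For any $0<a<b<\delta_0$ there is $\mu_0>0$
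such that for all $0<\mu<\mu_0$ the reduced $n+1$ body problem is universal in dimension $2n-2$
on every level with $a\le -hG^2\le b$.
\end{thm}

For example, hyperbolic sets are structurally stable. So for every compact hyperbolic set of every
symplectic diffeomorphism of $\R^{2n-2}$, each of these levels contains an invariant set on which
a return map is conjugate to it. The same applies to any other property which is $C^r$ open among
symplectic maps of a ball.

The dimension $2n-2$ is half the dimension of the cross section. We make no claim about universality
in the full dimension, about comparable masses, or about two planets of equal mass.

By the scaling symmetry and a reflection, we may assume from now on that $G=1$ and $h=-\delta$.

\section{Parabolic collision chains}
\label{sec:parab}

For $\mu=0$ the planets move on independent Kepler orbits. In a {\it collision chain}, two planets which meet
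may change their velocities, keeping their total momentum and total energy.

We describe the orbit of the $i$-th planet by its energy $E_i$, angular momentum $\sqrt2\,m_ip_i$,
longitude of perihelion $2\theta_i$, and time of perihelion passage $\tau_i$. These elements are canonical:
\begin{equation}
\label{eq:can}
dy_i\wedge dx_i-dE_i\wedge dt=2\sqrt2\,m_i\,dp_i\wedge d\theta_i-dE_i\wedge d\tau_i.
\end{equation}
The vector $\tau=(\tau_i)$ is always taken modulo $(1,\dots,1)$, so $\tau\in\R^{n-1}$.
Let $\calZ$ be the set of $z=(p,\theta)$ with $\sqrt2\sum m_ip_i=1$, modulo a common shift of the $\theta_i$.
Let $\bar p,\bar\theta$ be the averages of $p_1,p_2$ and of $\theta_1,\theta_2$ with weights $m_1,m_2$. Then
$$
q=\theta_2-\theta_1,\quad P=p_2-p_1,\quad \vartheta_j=\theta_j-\bar\theta,\quad p_j,\qquad j\ge3,
$$
are coordinates on $\calZ$, and the reduced symplectic form is
\begin{equation}
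\label{eq:omega}
\omega=2\sqrt2\Big(\frac{m_1m_2}{m_1+m_2}\,dP\wedge dq+\sum_{j\ge3}m_j\,dp_j\wedge d\vartheta_j\Big).
\end{equation}
We define the Hamiltonian vector field by $\omega(X_F,\cdot)=dF$, and denote its time one map by $\phi_F$.

Identify the plane with $\C$. An orbit with zero energy is the parabola
\begin{equation}
\label{eq:parab}
x=e^{2i\theta}(p+is)^2,\qquad t-\tau=\sqrt2\,(p^2s+s^3/3),\qquad s\in\R.
\end{equation}
The radial and tangential velocities are $\sqrt2s/|x|$ and $\sqrt2p/|x|$.
Consider two parabolas with $p_i,p_j\ne0$ and $\sin(\theta_j-\theta_i)\ne0$, and set
$$
a=\frac{p_i+p_j}2,\quad b=\frac{p_j-p_i}2,\quad \lambda=\tan\frac{\theta_j-\theta_i}2.
$$
They intersect transversely at two points. The first is given by $s_i=a\lambda+b/\lambda$, $s_j=-a\lambda+b/\lambda$.
The second is obtained by replacing $\lambda$ with $-1/\lambda$.
By (\ref{eq:parab}), the planets collide at the first point if $\tau_j-\tau_i$ equals
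\begin{equation}
\label{eq:tij}
t_{ij}^+=2\sqrt2\,\big(a^3(\lambda+\lambda^3/3)+ab^2(\lambda-1/\lambda)\big).
\end{equation}
Let $t_{ij}^-$ be the corresponding value for the second point. Then $t_{ji}^\pm=-t_{ij}^\pm$ and
\begin{equation}
\label{eq:D}
t_{ij}^+-t_{ij}^-=\frac{2\sqrt2}3D_{ij},\qquad D_{ij}=\Big(\frac{p_i+p_j}{\sin(\theta_j-\theta_i)}\Big)^3.
\end{equation}

We call $z\in\calZ$ {\it regular} if, for all distinct indices and all choices of signs, the numbers
$p_i$, $\sin(\theta_j-\theta_i)$, $D_{ij}$ and $t_{ij}^\pm+t_{jl}^\pm+t_{li}^\pm$ are nonzero.
The last sum is not identically zero, since only its first term has a pole at $\theta_i=\theta_j$.
Hence regular points form an open dense set.

An {\it encounter type} $\gamma$ is a choice of one planet $j$, the leader, and of a sign for each $i\ne j$.
Let $T_\gamma(z)$ be the vector with components $t_{ji}^\pm$ for $i\ne j$, and $0$ for $i=j$.
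If $z$ is regular and $\tau=T_\gamma(z)$, then the leader meets every other planet once,
at distinct times, and there are no other collisions.

\begin{lem}
\label{lem:enc}
Let $z$ be close to a regular point, and let $E^\pm\in\R^n$ be small with $\sum E_i^-=\sum E_i^+$.
Then near the parabolic encounter of type $\gamma$ there is a collision chain, unique up to time shift and rotation,
with initial elements $z,E^-$ and final energies $E^+$. Its final elements $z^+=Z_\gamma(z,E^-,E^+)$
and its initial and final perihelion times $\tau^\pm=T_\gamma^\pm(z,E^-,E^+)$ are analytic, and
\begin{equation}
\label{eq:Z}
Z_\gamma=z+X_F(z)+O(|E^-|^2+|E^+|^2),\qquad F=\langle E^+-E^-,T_\gamma\rangle.
\end{equation}
\end{lem}

\noindent{\it Proof.}
Take the collisions in their order along the orbit of the leader. Each collision point is a transverse intersection
of two known orbits. If the leader $j$ gives momentum $\Delta$ to the planet $i$, their energies change by
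$-\langle\dot x_j,\Delta\rangle$ and $\langle\dot x_i,\Delta\rangle$, up to $O(|\Delta|^2)$.
The velocities are independent, so the prescribed changes $\mp(E_i^+-E_i^-)$ determine $\Delta$
by the implicit function theorem. This gives all the orbits. The $n-1$ conditions of simultaneous arrival
then give $\tau^\pm$. If $E^+=E^-$, all $\Delta$ vanish and $z^+=z$.

At a collision with position $x$ and time $t$, the sum of the forms (\ref{eq:can}) for the two planets is
$d(y_i+y_j)\wedge dx-d(E_i+E_j)\wedge dt$. This is the same before and after the collision. So for fixed total energy,
$$
Z_\gamma^*\omega-\sum dE_i^+\wedge d\tau_i^+=\omega-\sum dE_i^-\wedge d\tau_i^-.
$$
Set $E^-=0$, $E^+=s\alpha$ with $\sum\alpha_i=0$. At $s=0$ we get
$\omega(\partial_sZ_\gamma,\cdot)=d\langle\alpha,T_\gamma\rangle$, which gives (\ref{eq:Z}).
\qed

\medskip

For $n=2$ we need one more encounter. At the first intersection point, reflect both velocities
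in the line of the total momentum. This preserves the energies and defines a map $\sigma$ of $\calZ$.
The velocities are proportional to $\zeta_l=s_l+ip_l$, where $\zeta_2=e^{iq}\zeta_1$.
The reflection changes the sign of $q$ and preserves $m_1\zeta_1+m_2\zeta_2$. For
$X=p_1+p_2=\mathrm{Im}\,(\zeta_1+\zeta_2)$ this gives
\begin{equation}
\label{eq:sigma}
q\circ\sigma=-q,\qquad X\circ\sigma=-X+\frac{2\bar p\,(m_1+m_2)^2(1+\cos q)}{|m_1+m_2e^{iq}|^2}.
\end{equation}
Here $\bar p\ne0$ is constant and $X=2\bar p+P(m_1-m_2)/(m_1+m_2)$. Thus $\sigma$ is a symplectic involution.
The relative velocity is not parallel to the total momentum and, since $m_1\ne m_2$, not orthogonal to it.
So it turns by an angle different from $0$ and $\pi$.
If $z$ and $\sigma(z)$ are regular, the construction of Lemma \ref{lem:enc} applies to this encounter too,
with (\ref{eq:Z}) replaced by $z^+=\sigma(z)+O(|E^-|+|E^+|)$.

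For $l=1,2$ let $e^l\in\R^n$ be the vector of negative energies with sum $-1$ for which the planets $2,\dots,n$
have a common period, equal to $l$ periods of the first planet. The vector $\alpha=e^2-e^1$ satisfies
$$
\alpha_1<0,\qquad \alpha_2,\dots,\alpha_n>0,\qquad \sum\alpha_i=0.
$$
Our trajectories will pass from the energies $\delta e^1$ to $\delta e^2$ by an encounter of type $\gamma$,
and back by an encounter of type $\gamma'$. By (\ref{eq:Z}), this moves $z$ by time $\delta$
along the flow of the Hamiltonian
$$
F_{\gamma\gamma'}=\langle\alpha,T_\gamma-T_{\gamma'}\rangle,
$$
up to $O(\delta^2)$. Let $\frh$ be the Lie algebra generated under the Poisson bracket by all $F_{\gamma\gamma'}$
and, if $n=2$, also by $D_{12}\circ\sigma$. Changing one sign in $\gamma$ shows that all $D_{ij}$ belong to $\frh$.

\begin{thm}
\label{thm:jets}
For $z$ in an open dense subset of $\calZ$, every $3$-jet at $z$ is the jet of a function in $\frh$.
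\end{thm}

In the next section we state a general criterion for universality, which is proved in section \ref{sec:crit}.
Theorem \ref{thm:jets} is proved in section \ref{sec:jets}. In the last section we shadow the collision chains
and deduce Theorem \ref{thm:main}.

\section{Hamiltonian systems with anti-integrable links}
\label{sec:general}

Consider a real analytic Hamiltonian flow on an energy level and an analytic cross section $\Sigma$ of dimension $2k+2d$.
Below, balls are complex unless called real, and holomorphic maps are real for real arguments.

A {\it chart} over an open set $U\subset\C^{2k}$ is a system of analytic coordinates $(z,u,v)$ on a part of $\Sigma$,
ranging over the real points of
$$
\{z\in U,\ u,v\in\C^d,\ |u|<1,\ |v|<1\},
$$
together with a positive constant multiple $\Omega$ of the symplectic form which extends holomorphically to this domain.
The chart has {\it error} $\eps$ if there the coefficients of $\Omega-\omega$ are bounded by $\eps$.
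Here $\omega$ is the standard form in the variables $z$ only.

A {\it link} over $V\subset U$ is a holomorphic map
$$
(z,u,v')\mapsto(z',u',v),\qquad z\in V,\quad |u|,|v'|<1,
$$
with values in the domain of the chart, such that for real arguments a trajectory goes from $(z,u,v)$
to $(z',u',v')$, in a positive time depending analytically on the arguments.
This is the cross form of Shilnikov \cite{Shil}. The pullbacks of $\Omega$ by the two end points coincide.
When $V$ is a ball with real center, this holds for complex arguments as well.
The link is {\it $\eps$-close} to a holomorphic map $g$ if
$$
|z'-g(z)|\le\eps,\qquad |u'|\le\eps,\qquad |v|\le\eps.
$$
The case $\eps=0$ is the anti-integrable limit in the variables $u,v$.

\begin{thm}
\label{thm:crit}
For any $k,d\ge1$ there exist $\eps_0>0$ and a finite set $\calK$ of real polynomials of degree at most $3$ on $\R^{2k}$,
whose time one maps take $\{|z|\le1\}$ into $\{|z|<2\}$, with the following property.
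Suppose there is a chart over $\{|z|<2\}$ with error $\eps_0$ and, for each $K\in\calK$, a link over $\{|z|<1\}$
which is $\eps_0$-close to $\phi_K$. Then the flow is universal in dimension $2k$.
\end{thm}

We need two simple facts about links. The first says that they can be joined in any order.

\begin{lem}
\label{lem:comp}
Let $\ell$ links satisfy $|u'|,|v|\le\eps_1\le1/10$ and $|z'-g_j(z)|\le\eps$, $j=1,\dots,\ell$.
Suppose that every pseudo-orbit $z_0\in V$, $|z_j-g_j(z_{j-1})|\le\eps$, stays in the domains of the successive links.
Then the links compose to a link over $V$ for which $|u'|,|v|\le\eps_1$ and $z'$ is the end of such a pseudo-orbit.
\end{lem}

\noindent{\it Proof.}
Fix $z_0,u_0,v_\ell$. Given intermediate values $(u_j,v_j)_{0<j<\ell}$ in the unit balls, the links determine
$z_1,\dots,z_\ell$ in turn, and then new intermediate values of norm at most $1/10$. This map is holomorphic.
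By the Cauchy estimate, it contracts the product of the balls of radius $1/2$ in the maximum norm.
Its fixed point is holomorphic in $z_0,u_0,v_\ell$, and real for real data.
\qed

\medskip

Now take a sequence of charts over the same $U$, possibly for different systems, with errors tending to $0$.
We call a map $g:V\to U$ {\it attainable} if for every $V'\Subset V$ these charts, from some index on,
have links over $V'$ whose distance to $g$ tends to $0$.
By Lemma \ref{lem:comp} and a diagonal argument, compositions and locally uniform limits of attainable maps are attainable.

Let $U_0\subset U$ be a ball with center $0$. Let $\frg$ be the set of holomorphic functions on $U_0$
whose local flows in $U_0$ consist of attainable maps. Recall Euler's method: if $g_\delta=\id+\delta X+o(\delta)$,
then pseudo-orbits of $g_\delta$ with error $o(\delta)$ and $[t/\delta]$ steps converge locally uniformly to
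trajectories of $X$. Apply this to $\phi_{\delta F}\circ\phi_{\delta F'}$ and to the commutator of
$\phi_{\sqrt\delta F}$ and $\phi_{\sqrt\delta F'}$. It follows that $\frg$ is closed under linear combinations
and Poisson brackets.

\begin{lem}
\label{lem:flow}
Suppose that $\frg$ realizes all $r$-jets at $0$ modulo constants. Take finitely many compositions of time one maps
of real polynomials of degree at most $r$, a compact set in the domain of each, and $R,\eps>0$.
For small $s>0$, replace $z$ by $z/s$ and $\Omega$ by $\Omega/s^2$.
Then, from some index on, the charts have error $\eps$ over $\{|z|<R\}$, and they have links which are $\eps$-close
to the given maps near the given compact sets.
\end{lem}

\noindent{\it Proof.}
Let $K=\sum_{j=1}^rK_j$, where $K_j$ is homogeneous of degree $j$. Ignoring constants, choose
$F_j=K_j+O(|z|^{r+1})$ in $\frg$. In the new coordinates, the Hamiltonian $\sum s^{2-j}F_j\in\frg$ becomes
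$\sum s^{-j}F_j(sz)=K+O(s)$. Fix a small $s$ and let the index tend to infinity.
\qed

\section{Proof of Theorem \ref{thm:crit}}
\label{sec:crit}

We regard affine maps $a(z)=Az+b$ as matrices, with the norm $\|A\|+|b|$. Let $\calA$ be the set of real
affine symplectic maps with $\|a-\id\|\le1/20$. Let $M$ be a large integer. Constants in $O(\cdot)$ depend only on $k,d$,
and constants in $O_M(\cdot)$ may also depend on $M$.

\begin{lem}
\label{lem:net}
Let $\eta>0$ be small, depending on $M$. Let $W$ be a set of real affine symplectic maps such that every point of $\calA$
is within $\eta$ of an element of $W$. Then every $a\in\calA$ is within $\eta/M^2$ of a product of $O(\log M)$
elements of $W$. One factor is within $\eta$ of $a$, and the others are $\id+O_M(\sqrt\eta)$.
\end{lem}

\noindent{\it Proof.}
The Lie algebra of the affine symplectic group equals its commutator, so it has a basis $Z_i=[Y_i,X_i]$.
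Let $t_j^2=2^{-j}R\eta$ for $0\le j\le J$, with $R$ and $J$ to be chosen.
For each pair $i,j$ take $b_1,b_2,b_3\in W$ within $\eta$ of
$$
e^{t_jX_i},\qquad e^{t_jY_i},\qquad (e^{t_jX_i}e^{t_jY_i})^{-1}.
$$
Then
$$
b_1b_2b_3=\id+O(\eta),\qquad b_2b_1b_3=b_1b_2b_3+t_j^2Z_i+O_M(\eta^{3/2}).
$$
Multiply these triples in a fixed order, choosing for each one of the two arrangements.
Let $w_*$ be the product in which exactly the triples with $j=0$ are rearranged. We obtain the products
$$
w_s=w_*+\sum s_iZ_i+O_M(\eta^{3/2}),
$$
where the $s_i$ are arbitrary multiples of $2^{-J}R\eta$ in $[-R\eta,R\eta)$.

Since $w_*=\id+O_M(\eta)$, there are $a_0,a_1\in W$ within $\eta$ of $a$ and $w_*^{-1}$. Then
$$
a^{-1}a_0a_1w_*=\id+\sum c_iZ_i+O(\eta^2),\qquad |c_i|\le C\eta,
$$
where $C$ depends only on $k$. Take $R=C+1$ and choose $s$ with $|s_i+c_i|\le2^{-J}R\eta$. We get
$a_0a_1w_s=a+O(2^{-J}\eta)+O_M(\eta^{3/2})$, so some $J=O(\log M)$ suffices.
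\qed

\medskip

Let $K$ be a real homogeneous cubic polynomial. We say that condition $S(\eps,\eta,K)$ holds if there is a chart
over $\{|z|<2\}$ with error $\eps$ which has the following links over $\{|z|<1\}$:
\begin{itemize}
\item[(a)] for every $a\in\calA$, a link $\eps$-close to a real affine symplectic map which is within $\eta$ of $a$;
\item[(b)] a link $\eps$-close to a holomorphic map $g$ with $|g-\phi_K|\le\eta$.
\end{itemize}

\begin{lem}
\label{lem:ren}
Let $M$ be large and $\eta$ small, depending on $M$. If $0<\eps\le\eta/M^3$ and $\|K\|\le2/M^2$,
then $S(\eps,\eta,K)$ implies $S(\eps/2,\eta/2,K')$ with $K'=K+O(\eta)$.
\end{lem}

\noindent{\it Proof.}
{\it Step 1. New links in the old chart.}
By Lemmas \ref{lem:comp} and \ref{lem:net}, for every $a\in\calA$ there is a link $L_a$ over $\{|z|<3/4\}$ which is
$O(\eps\log M)$-close to an affine symplectic map within $\eta/M^2$ of $a$.
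Here we use that all products of consecutive factors are within $1/10$ of the identity.

The $M$-th power of the link (b) is $O(M\eps)$-close over $\{|z|<3/4\}$ to $g^M=\phi_{MK}+O(M\eta)$.
Since the link preserves $\Omega$, the derivative of $g^M$ at $0$ is symplectic up to $O(M\eps)$.
So the $1$-jet of $g^M$ at $0$ is $a^{-1}+O(M\eps)$ for some $a=\id+O(M\eta)$ in $\calA$.
Composing with $L_a$ we get a link $L_*$ over $\{|z|<2/3\}$. It is $O(M\eps)$-close to a map $g_*$ such that
\begin{equation}
\label{eq:g*}
g_*=\phi_{MK}+O(M\eta),\qquad |g_*(0)|+\|Dg_*(0)-I\|=O(\eta/M^2).
\end{equation}
For all these links $|u'|,|v|\le\eps$.

\smallskip
{\it Step 2. Change of $u,v$.}
In the link $L_\id$ set $u=0$ and express $z$ through $z',v'$. This gives $u'=\chi_+(z',v')$ for $|z'|<0.7$.
Setting instead $v'=0$ gives $v=\chi_-(z,u)$. Both functions are bounded by $\eps$. Introduce the coordinates
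$$
\tilde u=\frac{u-\chi_+(z,v)}{\sqrt\eps},\qquad \tilde v=\frac{v-\chi_-(z,u)}{\sqrt\eps}.
$$
For $|z|<2/3$ and $|\tilde u|,|\tilde v|<1$, the contraction principle gives $u,v=O(\sqrt\eps)$.
Their derivatives are $O(\eps)$ in $z$ and $O(\sqrt\eps)$ in $\tilde u,\tilde v$.

Let $L$ be $L_a$ or $L_*$, and consider the composition $L_\id LL_\id$ over $\{|z|<1/2\}$.
The last factor receives a value of $u$ of size at most $\eps$. By the Cauchy estimate, replacing this value by $0$
changes its output by $O_M(\eps^2)$. Hence $u'-\chi_+(z',v')=O_M(\eps^2)$.
In the same way the first factor gives $v-\chi_-(z,u)=O_M(\eps^2)$.

We can take $(z,\tilde u,\tilde v')$ as arguments of the composed link. Indeed, the equations
$$
u=\chi_+(z,v)+\sqrt\eps\,\tilde u,\qquad v'=\chi_-(z',u')+\sqrt\eps\,\tilde v'
$$
determine $u,v'=O(\sqrt\eps)$ by the contraction principle. Let $\tilde g(z)$ be the value of $z'$ at $u=v'=0$.
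Since $\partial z'/\partial(u,v')=O_M(\eps)$, in the new coordinates the composed link is $O_M(\eps^{3/2})$-close to $\tilde g$.
For $L=L_a$, the map $\tilde g$ is $O(\eps\log M)$-close to an affine map $a+O(\eta/M^2)$.
For $L=L_*$, it satisfies (\ref{eq:g*}), because $M\eps\le\eta/M^2$.

\smallskip
{\it Step 3. Change of $z$.}
Choose a real linear map $S=I+O(\eps)$ which pulls back the $zz$ block of $\Omega$ at the old origin to $\omega$.
Set $z=S\hat z/M$ and replace $\Omega$ by $M^2\Omega$. By the Cauchy estimate and Step 2, over $\{|\hat z|<4\}$
$$
M^2\Omega=\omega+O(\eps/M)+O_M(\eps^{3/2})=\omega+O(\eps/M).
$$
Over $\{|\hat z|<3\}$ the composed links are $O_M(\eps^{3/2})$-close to
$\hat g(\hat z)=MS^{-1}\tilde g(S\hat z/M)$. They preserve $\Omega$, so
\begin{equation}
\label{eq:symp}
\hat g^*\omega=\omega+O(\eps/M),\qquad |\hat z|<2.
\end{equation}
Conjugation by $S$ does not affect the estimates for $\tilde g$, and the scaling multiplies Taylor terms
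of degree $j$ by $M^{1-j}$.

Given $a(z)=Az+b$ in $\calA$, use the link of Step 1 for the map $Az+b/M$.
The $1$-jet of $\hat g$ is then $a+O(\eta/M+M\eps\log M)=a+O(\eta/M)$, and the remainder is $O(\eps\log M/M)$.
By (\ref{eq:symp}), the $1$-jet is within $O(\eps/M)$ of an affine symplectic map.
For large $M$ this gives (a) with $\eps/2$ and $\eta/2$.

For $L=L_*$, the scaling turns $\phi_{MK}$ into $\phi_K$. By (\ref{eq:g*}),
$$
\hat g=\phi_K+Q+O(\eta/M),
$$
where $Q=O(\eta)$ is a homogeneous quadratic vector field. The terms of degree one in (\ref{eq:symp}) show that
the Lie derivative of $\omega$ along $Q$ is $O(\eta/M)$. Hence $Q=X_{K_1}+O(\eta/M)$ for a cubic $K_1=O(\eta)$.
Since $\phi_{K+K_1}=\phi_K+X_{K_1}+O(\eta/M^2)$, we get (b) with $\eps/2$, $\eta/2$ and $K'=K+K_1$.
\qed

\medskip

Fix $M$, a homogeneous cubic $K$ with $\|K\|=M^{-2}$, and a small $\eta$. Set $\eps_0=\eta/M^3$.
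Let $\calK$ consist of $K$ and of finitely many polynomials of degree at most $2$ whose time one maps
form an $\eta$-net in $\calA$. The hypothesis of Theorem \ref{thm:crit} gives $S(\eps_0,\eta,K)$.
The changes of $K$ under repeated use of Lemma \ref{lem:ren} sum to $O(\eta)$, which is less than $M^{-2}/2$.
So the lemma can be applied indefinitely, and the cubics converge to some $K_\infty\ne0$.
We obtain a sequence of charts, for the same flow, in which all $a\in\calA$ and $\phi_{K_\infty}$
are attainable on the unit ball.

Take $U_0=\{|z|<1/2\}$. The algebra $\frg$ contains all polynomials of degree at most $2$.
The map $-\id$ is a product of small unitary rotations, so it is attainable. Hence so is
$\phi_{K_\infty}^{-1}=(-\id)\phi_{K_\infty}(-\id)$. By conjugation, $\frg$ contains $F\circ\phi_{K_\infty}-F$
for every quadratic form $F$. For a suitable $F$ this function begins with the nonzero cubic $\pm\{K_\infty,F\}$.

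The lowest homogeneous parts of the elements of $\frg$ span a graded Lie algebra.
Homogeneous polynomials of a given degree form an irreducible representation of $\mathfrak{sp}(2k,\R)$.
So this algebra contains all cubics and, taking brackets with cubics, all higher degrees.
Thus $\frg$ realizes all jets at $0$, and Lemma \ref{lem:flow} applies for every order.

It remains to construct the invariant manifold. Let $f$ and $r$ be as in the definition of universality.
By the extension after restriction principle \cite{MS}, $f$ agrees on $B$ with a compactly supported
Hamiltonian diffeomorphism of $\R^{2k}$, which we also denote by $f$.
Take real balls $B'\Subset B''$, with $B\cup f(B)$ in the interior of $B'$.
Approximate the Hamiltonian of $f$ by one which is polynomial in $z$ and piecewise constant in time.
Lemma \ref{lem:flow} and the Cauchy estimates give a chart with arbitrarily small error, and a link
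$$
z'=f(z)+R_1,\qquad u'=R_2,\qquad v=R_3,
$$
where the $R_i(z,u,v')$ are arbitrarily small in $C^{r+3}$ for $z\in B''$ and real $|u|,|v'|\le1/2$.
Multiply the $R_i$ by a cutoff function of $z$, supported in $B''$ and equal to $1$ near $B'$.

For a pair of functions $\mathbf u,\mathbf v:\R^{2k}\to\R^d$ of $C^{r+3}$ norm at most $1/2$, the equation
$z'=f(z)+R_1(z,\mathbf u(z),\mathbf v(z'))$ defines a diffeomorphism $z'=g(z)$ close to $f$ in $C^{r+3}$.
Define a new pair by
$$
\mathbf u_{\rm new}(z')=R_2(z,\mathbf u(z),\mathbf v(z')),\qquad
\mathbf v_{\rm new}(z)=R_3(z,\mathbf u(z),\mathbf v(z')).
$$
The new pair is small in $C^{r+3}$, and this transformation contracts the $C^0$ distance.
So it has a fixed point which is small in $C^{r+2}$. For $z$ near $B$, the flow takes the point
$(z,\mathbf u(z),\mathbf v(z))$ of its graph to the point of the graph over $g(z)$.
The restriction of $\Omega$ to the graph is $C^{r+1}$-close to $\omega$.
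By Moser's argument, it becomes $\omega$ on $B'$ after a change of $z$ which is $C^{r+1}$-close to the identity.
This gives $\Psi$, and Theorem \ref{thm:crit} is proved.
\qed

\section{Proof of Theorem \ref{thm:jets}}
\label{sec:jets}

Write $w=(p_j,\vartheta_j)_{j\ge3}$. For generic $w$, a function $f\in\frh$ has a Laurent expansion in $q$
whose coefficients are polynomials in $P$. Take the lowest power of $q$. In its coefficient take the lowest
power of $P$ if $n\ge3$, and the highest if $n=2$. We obtain the {\it leading term}
$f^0=q^aP^bc(w)$, with {\it exponent} $(a,b)$. We ignore nonzero constant factors in leading terms.

By (\ref{eq:omega}), only the derivatives in $q,P$ contribute to the lowest possible power of $q$ in a bracket.
So if $g$ has exponent $(a',b')$, then
\begin{equation}
\label{eq:lead}
\frac{\{f,g\}^0}{qP}=\frac{f^0}{qP}\cdot\frac{g^0}{qP},\qquad\mbox{provided that}\quad ab'\ne a'b.
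\end{equation}
We shall find $2n-2$ functions $f_i\in\frh$ for which the $I_i=f_i^0/(qP)$ are functionally independent.

Let $n=2$. Take $f_1=D_{12}$ and $f_2=D_{12}-D_{12}\circ\sigma$. By (\ref{eq:sigma}), the coefficients of $q^{-3}$
in these functions are $X^3$ and $X^3+(4\bar p-X)^3$. Since $m_1\ne m_2$ and $\bar p\ne0$,
$$
f_1^0=q^{-3}P^3,\qquad f_2^0=q^{-3}P^2.
$$
The functions $I_1=q^{-4}P^2$ and $I_2=q^{-4}P$ are independent.

Let $n\ge3$. Take $f_1=D_{12}$ and $f_2=F_{\gamma\gamma'}$, where $\gamma$ and $\gamma'$ have the leaders $1$ and $2$
and all signs $+$. Then $f_2-(\alpha_1+\alpha_2)t_{12}^+$ has no pole at $q=0$, and $\alpha_1+\alpha_2\ne0$.
For $j=3,\dots,n$ take
$$
f_{2j-3}=\{D_{12},D_{1j}\},\qquad f_{2j-2}=\{D_{12},m_1D_{1j}+m_2D_{2j}\}.
$$
If $g$ has no pole at $q=0$, the coefficient of $q^{-4}$ in $\{D_{12},g\}$ is a nonzero multiple of
$(p_1+p_2)^3\,\partial_Pg|_{q=0}$. At $q=0$, the function $m_1D_{1j}+m_2D_{2j}$ has no term linear in $P$.
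So (\ref{eq:tij}) and (\ref{eq:D}) give
$$
f_1^0=\frac{\bar p^3}{q^3},\quad f_2^0=\frac{\bar pP^2}{q},\quad
f_{2j-3}^0=\frac{\bar p^3(\bar p+p_j)^2}{q^4\sin^3\vartheta_j},\quad
f_{2j-2}^0=\frac{\bar p^3(\bar p+p_j)P}{q^4\sin^3\vartheta_j}.
$$
Suppose that a tangent vector annihilates all $dI_i$, and let $\nu=d\bar p/\bar p$ on this vector.
From $I_1$ and $I_2$ we get $dq/q=2\nu/3$ and $dP/P=\nu/3$.
From $I_{2j-3}/I_{2j-2}=(\bar p+p_j)/P$ we get $dp_j=\nu(p_j-2\bar p)/3$.
Differentiating the constraint $(m_1+m_2)\bar p+\sum_{j\ge3}m_jp_j=1/\sqrt2$, we find
$$
\nu\Big(\frac1{\sqrt2}+2\bar p\Big(m_1+m_2-\sum_{j\ge3}m_j\Big)\Big)=0.
$$
At a generic point this gives $\nu=0$, and then $d\vartheta_j=0$. So the $I_i$ are independent.

In both cases, take $l$ successive brackets of $f_1$ with $f_2$. The exponent of the result is $(-3-4l,3+l)$
for $n=2$, and $(-3-2l,l)$ for $n\ge3$. It is never parallel to the exponent of $f_2$, so (\ref{eq:lead}) applies at each step.
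As $l\to\infty$, its direction tends to $(-4,1)$ or $(-2,1)$ respectively, which is not parallel to the exponent of any $f_i$.
So for large $l$ we can apply (\ref{eq:lead}) to any bounded number of further brackets.
Thus for every $R$ the leading terms of $\frh$ include
\begin{equation}
\label{eq:mon}
qP\prod I_i^{l_i},\qquad 1\le l_i\le R\ \ (i\ne2),\quad l_2\ge l(R).
\end{equation}
No nonzero polynomial vanishes at all these vectors $(l_i)$.

Near a generic point the $\log|I_i|$ are coordinates, in which the products in (\ref{eq:mon}) are exponentials.
A linear functional on $3$-jets, applied to such an exponential, gives a polynomial in $(l_i)$ times a nonzero factor.
Hence we can choose finitely many functions (\ref{eq:mon}) whose $3$-jets at this point form a basis.

For the corresponding $f\in\frh$, the functions $s^{-a}t^{-b}f(sq,tP,w)$ converge with derivatives to $f^0$,
when first $s\to0$ and then $t\to0$ (for $n=2$, $t\to\infty$).
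So the determinant of their $3$-jets is not identically zero. It is meromorphic on the complexification of $\calZ$,
and therefore nonzero on an open dense subset of $\calZ$.
\qed

\section{Proof of Theorem \ref{thm:main}}

Fix a regular point $z_*$ for which Theorem \ref{thm:jets} holds. For $n=2$ we also require $\sigma(z_*)$ to be regular
and to represent a different pair of orbits. Take linear coordinates $z$ on $\calZ$ in which $z_*=0$ and $\omega$ is standard.
Let $U$ be a small complex ball around $z_*$, independent of $\delta$. For $n=2$ we add to $U$ a small ball around $\sigma(z_*)$.

\medskip
{\it The chart.}
Let $\Pi_i(E_i)$ be the Kepler periods. For $l=1,2$ consider the map
$$
E\mapsto(l\Pi_1,\Pi_2,\dots,\Pi_n)\bmod(1,\dots,1),\qquad \sum E_i=-\delta.
$$
It vanishes at $\delta e^l$. It is a local diffeomorphism there, because all $\Pi_i'>0$.
The periods are homogeneous of degree $-3/2$, so the inverse map satisfies
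\begin{equation}
\label{eq:calE}
\calE_l(\tau)=\delta e^l+O(\delta^{5/2}|\tau|),\qquad D\calE_l=O(\delta^{5/2}),
\end{equation}
for complex $|\tau|\le\delta^{-1}$.

Let $\Sigma$ be the cross section on which the first planet is at the aphelion of its osculating ellipse.
We use the part of $\Sigma$ where the energies are close to $\delta e^1$ and the other planets are near their aphelia.
Let $\delta^{-1/2}u$ and $\delta^{-1/2}v$ be the vectors of the previous and of the next osculating perihelion times.
For $\mu=0$ we have $E=\calE_1(\delta^{-1/2}(v-u))$. By (\ref{eq:can}) and (\ref{eq:calE}),
$(z,u,v)$ is a chart over $U$ with error $O(\delta^{3/2})$.
The aphelia lie in different directions, so the perturbation in (\ref{eq:H}) is holomorphic there.
By the implicit function theorem, the same statement holds for $\mu$ small, depending on $\delta$.

\medskip
{\it Links for $\mu=0$.}
Consider a chain which leaves $\Sigma$ with energies $E$ and has an encounter of type $\gamma$.
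Then, with energies $E'$, the first planet makes two revolutions and the others make one.
After an encounter of type $\gamma'$ the chain returns to $\Sigma$ with energies $E''$.
Given $(z,u,v')$, set $z_1=Z_\gamma(z,E,E')$. The conditions on the chain are
\begin{equation}
\label{eq:chain}
\begin{aligned}
E&=\calE_1\big(T_\gamma^-(z,E,E')-\delta^{-1/2}u\big),\\
E'&=\calE_2\big(T_{\gamma'}^-(z_1,E',E'')-T_\gamma^+(z,E,E')\big),\\
E''&=\calE_1\big(\delta^{-1/2}v'-T_{\gamma'}^+(z_1,E',E'')\big).
\end{aligned}
\end{equation}
By (\ref{eq:calE}), the right hand side is a contraction. For $z\in U$ and $|u|,|v'|<2$ we get a holomorphic solution
with $E,E''=\delta e^1+O(\delta^2)$ and $E'=\delta e^2+O(\delta^{5/2})$. Lemma \ref{lem:enc} gives
\begin{equation}
\label{eq:link}
z'=z+\delta X_{F_{\gamma\gamma'}}(z)+O(\delta^2),\qquad u',v=O(\delta^{1/2}).
\end{equation}
For $n=2$ we may use the reflecting encounter in place of $\gamma$. Then $z'=\sigma(z)+O(\delta)$.

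There are no extra collisions. We need this also for complex data, in the following form.
Join the initial time, the collision times and the final time by a polygon in the complex $t$ plane.
We claim that, for small $U$ and $\delta$, the complex bilinear squares of $x_i$ and $x_i-x_j$
do not vanish on this polygon, except at the prescribed collisions.

Fix a large $t_0$. Within time $t_0$ of an encounter, the claim follows from regularity by continuity.
Near a prescribed collision at time $t_c$, the vector $(x_i-x_j)/(t-t_c)$ is close to a nonzero real vector.
Next, suppose that $t$ is at distance at least $t_0/2$ from the perihelion times of the planet $i$.
Its major semiaxis $a$ is of order $\delta^{-1}$, and its eccentricity is $e=1+O(\delta)$.
By (\ref{eq:calE}) and (\ref{eq:chain}), the periods have argument $O(\delta)$ in the first and last flights,
and small imaginary parts in the middle flight. So the mean anomaly $\ell$, counted from the nearest perihelion,
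is nearly real in direction, and $|\ell|\ge ct_0\delta^{3/2}$.

Let $\psi_0-\sin\psi_0=\mathrm{Re}\,\ell$. Then $\delta/\psi_0^2=O(t_0^{-2/3})$.
So Kepler's equation $\psi-e\sin\psi=\ell$ shows that $\psi/\psi_0$ is close to $1$, uniformly in $\delta$.
In the axes of the ellipse, $x_i=a(\cos\psi-e,\pm\sqrt{1-e^2}\sin\psi)$. Hence, up to a small relative error,
$x_i$ is a real vector in the direction of the aphelion. These directions are different for different planets.
Finally, when the first planet passes its perihelion in the middle of the flight, the others are at distance
of order $\delta^{-1}$. This proves the claim.

\medskip
{\it Links for $\mu>0$.}
Fix $\delta$. We show that the links persist on the complex domain. This is a holomorphic version
of the shadowing theorems in \cite{BM,BN,Bol:bill}.

A collision is described by $4n$ parameters: its time $t_c$, the state just before it (with $x_i=x_j$),
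and the angle $\beta$ by which the relative velocity turns. In our chains the energy transferred
is $\pm\delta\alpha_i+O(\delta^2)$, so $\beta/\delta$ is close to a nonzero real number.
For the reflecting encounter, $\beta$ is close to a real angle different from $0$ and $\pi$.

Let $w^\pm$ be the relative velocities before and after the collision, and $|w|$ their common length.
The Kepler problem $\xi''=-(m_i+m_j)\xi/|\xi|^3$ has a hyperbolic solution with these asymptotic velocities.
In its principal axes it is
$$
\xi=a_0\big(e_0-\cosh\psi,\ \sqrt{e_0^2-1}\,\sinh\psi\big),\qquad s=\frac{a_0}{|w|}(e_0\sinh\psi-\psi),
$$
where $s$ is time, $a_0=(m_i+m_j)/|w|^2$ and $e_0=1/|\sin(\beta/2)|$.
These formulas continue analytically to our complex parameters, with $\psi$ real.
On this path $|\xi|=a_0(e_0\cosh\psi-1)\ne0$, and $s$ goes to infinity in nearly real directions.

For $\mu>0$ we assign to the same $4n$ parameters a solution of system (\ref{eq:H}).
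At time $t_c$ let the pair have relative position $\mu\xi(0)$ and relative velocity $\xi'(0)$,
and leave all other variables as in the chain. Continue the solution along the path $t=t_c+\mu s(\psi)$
until $|t-t_c|$ reaches a small constant.

For $|\psi|\le\psi_1$ the rescaled equations are a regular perturbation of the Kepler problem,
so $(x_i-x_j)/\mu$ and the relative velocity converge to $\xi$ and $\xi'$ as $\mu\to0$.
For $|\psi|\ge\psi_1$, as long as the relative velocity stays close to $w^\pm$, so does $(x_i-x_j)/(t-t_c)$.
The singular force is then $O(\mu|t-t_c|^{-2})$, and its integral is $O(1/|s(\psi_1)|)$.
All other terms of the equations are regular. So for large $\psi_1$ the relative velocity does stay close to $w^\pm$.
Let $\mu\to0$ and then $\psi_1\to\infty$. We see that the states at the two ends converge to those of the chain,
locally uniformly in the complex parameters. From there we return to the polygon,
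where by the claim the perturbation is regular.

Now match these local solutions with each other, and with the end points on $\Sigma$.
Fix $(z,u,v')$, the initial time and the initial rotation angle. If there are $m$ collisions, we get $4n(m+1)$
holomorphic equations. The unknowns are the $4nm$ collision parameters and $4n$ more:
$v,z',u'$, the final time, the final rotation angle, and the final values of $H_\mu$ and $G$.
As $\mu\to0$ the equations converge locally uniformly, and hence with derivatives.
For $\mu=0$, the applications of the implicit function theorem in Lemma \ref{lem:enc} reduce them
to the contraction (\ref{eq:chain}). So their Jacobi matrix is invertible, and the solution persists for small $\mu$.

The paths of integration depend continuously on the data. By local uniqueness, we obtain a single holomorphic solution
for $z$ in a slightly smaller $U$ and $|u|,|v'|<1$. For real data it is real and has no collisions.
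Thus there is $\mu_1(\delta)>0$, locally bounded away from $0$, such that for $0<\mu<\mu_1(\delta)$
the $n+1$ body problem has links satisfying (\ref{eq:link}). For $n=2$ it also has links
$O(\delta^{1/2})$-close to $\sigma$ near $z_*$ and near $\sigma(z_*)$.

\medskip
{\it Conclusion.}
Take any sequence $(\delta,\mu)$ with $\delta\to0$ and $0<\mu<\mu_1(\delta)$. The errors of the charts tend to $0$.
By (\ref{eq:link}), Lemma \ref{lem:comp} and Euler's method, the flows of the functions
$F_{\gamma\gamma'}=-F_{\gamma'\gamma}$ are attainable. For $n=2$ so is $\sigma$, and hence the flow of $D_{12}\circ\sigma$.
Therefore $\frh\subset\frg$ on a small ball around $z_*$.

By Theorem \ref{thm:jets}, Lemma \ref{lem:flow} applies with $r=3$ to the finite set $\calK$.
So the hypothesis of Theorem \ref{thm:crit}, with $k=d=n-1$, holds for all but finitely many terms of the sequence.
Since the sequence was arbitrary, there is $\delta_0>0$ such that it holds whenever $\delta<\delta_0$
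and $0<\mu<\mu_1(\delta)$. Theorem \ref{thm:main} follows, with $\mu_0=\inf_{[a,b]}\mu_1$.
\qed

\begin{thebibliography}{99}

\bibitem{Aubry} S. Aubry and G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability.
Physica D 43 (1990), 199--219.

\bibitem{Bol:sphere} S. Bolotin, Chaotic dynamics for the two body problem on a sphere. arXiv preprint, November 2025.

\bibitem{Bol:bill} S. Bolotin, Degenerate billiards in celestial mechanics. Regul. Chaotic Dyn. 22 (2017); arXiv:1612.08907.

\bibitem{BM} S. Bolotin and R. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem.
Celestial Mech. Dynam. Astronom. 77 (2000), 49--75.

\bibitem{BN} S. Bolotin and P. Negrini, Variational approach to second species periodic solutions of Poincar\'e
of the 3 body problem. Discrete Contin. Dyn. Syst. 33 (2013); arXiv:1104.2288.

\bibitem{BD} C. Bonatti and L. D\'\i az, On maximal transitive sets of generic diffeomorphisms.
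Publ. Math. IH\'ES 96 (2003), 171--197.

\bibitem{BG} A. Bouland and T. Giurgica-Tiron, Efficient universal quantum compilation:
an inverse-free Solovay--Kitaev algorithm. arXiv:2112.02040.

\bibitem{DN} C. Dawson and M. Nielsen, The Solovay--Kitaev algorithm. Quantum Inf. Comput. 6 (2006), 81--95.

\bibitem{GM} M. Garrido and P. Mart\'\i n, Universal dynamics in a family of celestial mechanics models. arXiv:2610.09966.

\bibitem{GT} V. Gelfreich and D. Turaev, Universal dynamics in a neighborhood of a generic elliptic periodic point.
Regul. Chaotic Dyn. 15 (2010), 159--164.

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders
in conservative and dissipative two-dimensional maps. Nonlinearity 20 (2007), 241--275.

\bibitem{GK} A. Gorodetski and V. Kaloshin, On the Hausdorff dimension of oscillatory motions in three-body problems.
arXiv:2610.25750.

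\bibitem{GMPS} M. Guardia, P. Mart\'\i n, J. Paradela and T. Seara, Hyperbolic dynamics and oscillatory motions
in the 3 body problem. arXiv:2207.14351.

\bibitem{GP} M. Guardia and J. Paradela, Partially hyperbolic dynamics in the 3-body problem. arXiv:2512.02133.

\bibitem{LR} F. Loray and J. Rebelo, Minimal, rigid foliations by curves on $\C P^n$.
J. Eur. Math. Soc. 5 (2003), 147--201.

\bibitem{MS} D. McDuff and D. Salamon, Introduction to Symplectic Topology. Oxford University Press, 3rd edition, 2017.

\bibitem{Moser} J. Moser, Stable and Random Motions in Dynamical Systems. Princeton University Press, 1973.

\bibitem{Poi} H. Poincar\'e, Les M\'ethodes Nouvelles de la M\'ecanique C\'eleste, vol. 3. Gauthier-Villars, 1899.

\bibitem{Shil} L. Shilnikov, On a Poincar\'e--Birkhoff problem. Math. USSR Sb. 3 (1967), 353--371.

\bibitem{Tur1} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos
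in non-hyperbolic area-preserving maps. Nonlinearity 16 (2003), 123--135.

\bibitem{Tur2} D. Turaev, Maps close to identity and universal maps in the Newhouse domain.
Comm. Math. Phys. 335 (2015), 1235--1277.

\end{thebibliography}

\end{document}
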